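\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb T^3}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bu}{\mathbf u}
\newcommand{\bW}{\mathbf W}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bX}{\mathbf X}
\newcommand{\by}{\mathbf y}
\newcommand{\bT}{\boldsymbol\Theta}
\newcommand{\bnu}{\boldsymbol\nu}
\newcommand{\eps}{\varepsilon}
\newcommand{\w}[1]{{:}#1{:}}
\newcommand{\ip}[1]{\langle #1\rangle}
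\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\tri}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Invariant Gibbs measure for the three-dimensional\\ Anderson nonlinear wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the defocusing cubic wave equation on the three-dimensional torus whose linear part is the Anderson Hamiltonian with white noise potential. For almost every realization of the noise and every coupling constant we construct the associated $\Phi^4_3$ measure, which is singular with respect to the Anderson free field. We prove that the truncated renormalized equations converge, almost surely and globally in time, to a flow which leaves this measure invariant. The proof uses spectral cluster and Strichartz estimates for the Anderson Hamiltonian which match the classical ones up to an arbitrarily small loss, and an induction on scales in which the linearized flow is controlled by Poisson brackets.
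\end{abstract}

\noindent\textbf{A.M.S. subject classification:} 35L71, 60H30 (Primary); 60H25, 81T08

\noindent\textbf{Keywords:} Anderson Hamiltonian, nonlinear wave equation, $\Phi^4_3$ measure, invariant measures, Strichartz estimates

\tableofcontents

\section{Introduction}

The subject of this paper is the hyperbolic equation
\begin{equation}\label{eq:formal}
\partial_t^2u+\text{``$(-\Delta+\xi)u$''}=-\lambda\,\text{``$u^3$''},\qquad t\in\R,\ x\in\T=(\R/\mathbb Z)^3,
\end{equation}
where $\xi$ is a spatial white noise and $\lambda>0$. Our aim is to construct the formal Gibbs measure
\begin{equation}\label{eq:formalmeasure}
\exp\Big(-\frac12\ip{u,(-\Delta+\xi)u}-\frac12\int|\partial_tu|^2-\frac\lambda4\int u^4\Big)\mathcal D(u,\partial_tu)
\end{equation}
and a global flow of \eqref{eq:formal} which preserves it.

Invariant Gibbs measures for Hamiltonian PDEs have been studied extensively since the works of Bourgain \cite{B94,B96}. For the wave equation without potential, the two-dimensional case is treated in \cite{OT}. Dimension three is much harder, since the field has regularity below $-1/2$ and the Gibbs measure is singular with respect to the free field \cite{BG21}. After progress on quadratic and Hartree nonlinearities \cite{GKO,OOT,Br}, the cubic case was settled by Bringmann, Deng, Nahmod and Yue \cite{BDNY}. Their proof uses a paracontrolled ansatz together with lattice point counting and random tensor estimates in Fourier space.

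The operator $-\Delta+\xi$, called the Anderson Hamiltonian, needs a renormalization of its own. It was constructed in \cite{AC} in dimension two and in \cite{L,GUZ} in dimension three, and \cite{GUZ} also solves \eqref{eq:formal} for data of finite energy. Barashkov, De Vecchi and Zachhuber \cite{BDZ} constructed the measure \eqref{eq:formalmeasure} on $\mathbb T^2$ and proved its invariance. See \cite{EMR} for the parabolic problem in dimension two and \cite{DM} for the Schr\"odinger equation in dimension one. In dimension three, $\Phi^4$ measures without translation invariance are known for smooth backgrounds \cite{BDFT,DFT}. To our knowledge, neither the measure \eqref{eq:formalmeasure} nor its dynamics had been constructed.

The potential is not a lower order term here. The eigenfunctions of the Anderson Hamiltonian only have H\"older regularity $1/2-$, and there is no Fourier basis in which to count resonances. Moreover, Fermi's golden rule predicts that a wave is scattered by $\xi$ at a rate independent of its frequency, so that white noise is critical for wave propagation in dimension three.

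Let $\HH$ be the Anderson Hamiltonian, shifted so that its lowest eigenvalue is $1$. Put $\Lambda=\sqrt\HH$ and let $\cH^s$ be the space with norm $\|\Lambda^sf\|_{L^2}$. Let $(f_k)$ be a real orthonormal basis with $\Lambda f_k=\omega_kf_k$, and let $E_M$ be the span of the $f_k$ with $\omega_k<M$. Fix a smooth even function $\rho$, non-increasing on $\R_+$, equal to $1$ on $[0,1/2]$ and non-zero exactly on $(-1,1)$. Set
\[
\rho_M=\rho(\Lambda/M),\qquad G_M=\rho_M^2\HH^{-1},\qquad \gamma_M(x)=m+6\lambda^2\int G_M(x,y)^3\,dy .
\]
The mass $m\in\R$ is arbitrary; in particular it can be used to undo the shift. Wick powers of a function in $E_M$ are taken with the variance $G_M(x,x)$. We define
\[
V_M(u)=\int\frac\lambda4\w{u^4}+\frac12\gamma_M\w{u^2}\,dx,\qquad \cN_M(u)=\lambda\w{u^3}+\gamma_Mu,
\]
and we consider, for dyadic $M$, the regularized equation
\begin{equation}\label{eq:M}
\partial_t^2u+\HH u+\rho_M^2\,\cN_M(u)=0,\qquad u(t)\in E_M .
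\end{equation}
We write $\bu=(u,\partial_tu)$ and denote the flow of \eqref{eq:M} by $\Phi^M_t$. Let $\mu^{\HH}$ be the Gaussian measure with covariance $\HH^{-1}$ (the Anderson free field) and let $\mu^{\mathbb I}$ be the white noise measure. Let $\nu_M$ be the probability measure proportional to $e^{-V_M}\,(\rho_M)_*\mu^{\HH}$. By Liouville's theorem, $\Phi^M_t$ preserves $\bnu_M=\nu_M\otimes(\rho_M)_*\mu^{\mathbb I}$.

We first give a meaning to \eqref{eq:formalmeasure}.

\begin{proposition}\label{prop:measure}
For almost every $\xi$ and all $\lambda>0$, $m\in\R$, $\kappa>0$, the measures $\nu_M$ converge weakly on $\cH^{-1/2-\kappa}$ to a probability measure $\nu$. This measure is not Gaussian, and it is singular with respect to $\mu^{\HH}$.
\end{proposition}

Put $\bnu=\nu\otimes\mu^{\mathbb I}$ and $\mathcal S=\cH^{-1/2-\kappa}\times\cH^{-3/2-\kappa}$. Our main result is the following.

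\begin{theorem}\label{thm:main}
For almost every $\xi$ and all $\lambda>0$, $m\in\R$, $\kappa>0$, there is a measurable map $\Phi:\mathcal S\to C(\R;\mathcal S)$ with the following properties.
\begin{enumerate}
\item Let $\bu_0\sim\bnu$ and $\mathbf g\sim\mu^{\HH}\otimes\mu^{\mathbb I}$ be independent. Almost surely, the solutions of \eqref{eq:M} with initial data
\begin{equation}\label{eq:data}
\rho_M^2\bu_0+\rho_M(1-\rho_M^2)^{1/2}\mathbf g
\end{equation}
converge to $t\mapsto\Phi_t\bu_0$ in $C([-T,T];\mathcal S)$ for every $T$, at a polynomial rate in $M$.
\item If $\mathbf v_M\sim\bnu_M$ are any initial data converging in probability to $\bu_0$ in $\mathcal S$, then $\Phi^M\mathbf v_M\to\Phi\bu_0$ in probability in $C(\R;\mathcal S)$.
\item Each $\Phi_t$ preserves $\bnu$. For all $s,t\in\R$ one has $\Phi_0=\mathrm{Id}$ and $\Phi_{s+t}=\Phi_t\circ\Phi_s$, $\bnu$-almost surely.
\end{enumerate}
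\end{theorem}

The second term in \eqref{eq:data} lives at frequencies between $M/2$ and $M$. It restores the variance removed by the smooth cutoff, and the limit does not depend on it.

The linear input to the proof is a comparison of the Anderson resolvent with the Euclidean one at high energy. It has the following consequence, which may be of independent interest. The exponents are the classical ones for the Laplacian \cite{So}. Strichartz estimates with white noise potential on surfaces were obtained in \cite{MZ}.

\begin{theorem}\label{thm:linear}
Let $\pi_n=1_{[n,n+1)}(\Lambda)$. Almost surely, for every $\eps>0$,
\[
\|\pi_n\|_{L^2\to L^4}\lesssim n^{1/4+\eps},\qquad
\|e^{it\Lambda}f\|_{L^4([0,1]\times\T)}\lesssim\|f\|_{\cH^{1/2+\eps}} .
\]
\end{theorem}

Let us describe the proof of Theorem \ref{thm:main}. We make no ansatz for the solution. We compare the truncations $M$ and $2M$ and gain a power of $M$, so all estimates may lose a factor $M^\eps$. There are three steps.
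\begin{enumerate}
\item The linearized equation is perturbative outside a space of low dimension. Consequently $D\Phi^M_t$ is controlled by the Poisson brackets of a small family of observables (Proposition \ref{prop:criterion}).
\item If $D\Phi^M_t$ is under control, then the observables take almost the same values along $\Phi^M$ and $\Phi^{2M}$ (Proposition \ref{prop:consistency}). No stability of $\Phi^{2M}$ is needed here.
\item Under a Gibbs measure, a small function with controlled derivatives has small Poisson brackets (Lemma \ref{lem:bracket}). So the brackets at the two scales are close, and step 1 controls $D\Phi^{2M}_t$.
\end{enumerate}

Several ingredients come from earlier work. The variational argument in Section \ref{sec:coupling} is a crude form of the method of Barashkov and Gubinelli \cite{BG20,BG21}. The iterated Poincar\'e inequality follows an idea of \cite{AW}, and estimates of random operators by tensor flattenings are central in \cite{DNY,Br,BDNY}. Invariance was used to compare truncations in \cite{BB}, and replacing a force by its conditional expectation is the Mori--Zwanzig procedure \cite{CHK}. Step 3 uses the classical KMS identity \cite{GV} and is inspired by the $C^0$ rigidity of Poisson brackets \cite{CV}. The resolvent estimate uses a self-consistent equation, as in random matrix theory and in \cite{BDH}.

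\begin{remark}
As in \cite{BDZ,BDNY}, the solution is defined as the limit of the regularized solutions. Our counterterms are those of the Anderson free field, so they depend on $x$ and $\xi$. In dimension two they can be replaced by constants \cite{BDZ}; we do not prove this in dimension three. The proof also applies when $\xi=0$, where it gives another proof of a version of the theorem of \cite{BDNY}.
\end{remark}

Section \ref{sec:prel} collects facts on the Anderson Hamiltonian and on Gaussian measures. Section \ref{sec:measure} constructs the Gibbs measure. Section \ref{sec:local} studies the linearized equation, and Section \ref{sec:global} contains the induction on scales and the proof of Theorem \ref{thm:main}. The linear estimates are proved in Appendix \ref{app}.

\medskip\noindent\textbf{Notation.} Outside the appendix, $\xi$ is fixed. Implicit constants may depend on $\xi,\lambda,m$, on the time horizon and on the small exponents $\eps,\delta$. Exponents called $c,C$ are absolute unless stated otherwise, and $M$ is always large. We write $\|\cdot\|$ for the $L^2$ norm and for operator norms, and $r$ for the distance between $x,y\in\T$. Products of kernels are pointwise: $G_M^3$ is the operator with kernel $G_M(x,y)^3$.

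We write $X\prec A$ if $\|X\|_{L^p(\text{probability})}\lesssim_{p,\eps}M^\eps A$ for all $p<\infty$ and $\eps>0$, and we use the same symbol for deterministic $X$. A quantity is \emph{negligible} if it is $O(M^{-n})$ for all $n$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. If $X\prec M^CA$, then $X\prec A$ is equivalent to $|X|\le M^\eps A$ w.o.p. for each $\eps$. Polynomial expressions in the fields are H\"older continuous in space and time with constants $\prec M^C$; along the flows this follows from conservation of energy. Their suprema are therefore handled by a union bound on a grid, which we do not repeat.

\section{Preliminaries}\label{sec:prel}

\subsection{The Anderson Hamiltonian}

Let $a\ge0$ be a smooth, even, compactly supported mollifier. Put $\xi_\ell=a_\ell*\xi$ and $\varrho_\ell=a_\ell*a_\ell$. We use the following known facts.

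\begin{theorem}\label{thm:known}
There are constants $c_\ell=\int\varrho_\ell(x)(4\pi|x|)^{-1}dx+O(|\log\ell|)$ and a random self-adjoint operator $H$ such that, almost surely:
\begin{enumerate}
\item $\|(-\Delta+\xi_\ell+c_\ell+i)^{-1}-(H+i)^{-1}\|=O(\ell^c)$ as $\ell\to0$ along dyadic numbers.
\item There are $X\in\bigcap_{s<1/2}\mathcal C^{s}$ and $\mathsf Z\in\mathcal C^{-1+c}$ such that the form of $H$ has domain $e^XH^1$ and takes the value $\int e^{2X}|\nabla v|^2+\ip{\mathsf Z,v^2}$ at $e^Xv$.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite{L,GUZ} for the construction and \cite{GUZ,MvZ,MO} for the form. The rate holds because the resolvent is a locally Lipschitz function of the model, and the renormalized models converge at a polynomial rate in every $L^p$ \cite{HP,HL}.
\end{proof}

Write a ground state as $\psi=e^Xv$ with $v\ge0$. Since $\mathsf Z$ is the divergence of a bounded vector field plus a constant, $v$ solves a divergence form equation with continuous leading coefficients and bounded lower order ones. Thus $v\in W^{1,p}$ for all $p<\infty$, and $v>0$ by Harnack's inequality. It follows that $\psi^{\pm1}\in\mathcal C^s$ for $s<1/2$ and
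\[
\ip{\psi g,\HH\psi g}=\int\psi^2(|\nabla g|^2+g^2),\qquad g\in H^1 .
\]
By interpolation, $\cH^s=H^s$ for $0\le s<1/2$. The operator $\HH$ satisfies Aronson's heat kernel bounds and the De Giorgi--Nash estimates, and its wave equation has propagation speed one. By the argument of \cite{CGT}, for every even Schwartz function $\varphi$, every $n$ and $K\ge1$,
\begin{equation}\label{eq:kernel}
|\varphi(\Lambda/K)(x,y)|\lesssim K^3(1+Kr)^{-n},\qquad |G_K(x,y)|\lesssim(r+1/K)^{-1}.
\end{equation}
Also $G_K(x,y)\gtrsim1/r$ when $Kr$ is large. In particular $\dim E_K\lesssim K^3$, Bernstein's inequalities hold, and normalized elements of $E_K$ have H\"older norms $\lesssim K^C$. For $\varphi\in C_c^\infty(0,\infty)$ and $K\le4M$, the kernel of $e^{it\Lambda}\varphi(\Lambda/K)$ is negligible when $r\ge|t|+M^\eps/K$.

The next statement is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:hadamard}
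Almost surely, for all $\delta>0$, $\varphi\in C_c^\infty(1/4,4)$ and $1\le K\le4M$, the kernel of $e^{it\Lambda}\varphi(\Lambda/K)$ is given for $|t|\le M^{-\delta}$ by
\[
\int e^{it\omega}\Big(\varphi(\omega/K)\frac{\omega\sin(\omega r)}{2\pi^2r}+\mathsf e(\omega,x,y)\Big)d\omega,\qquad|\mathsf e|\prec Kr^{-1/2}\ip{\omega/K}^{-2}.
\]
The bound is uniform for $\varphi$ in bounded sets.
\end{proposition}

The first term is the kernel of $e^{it|\nabla|}\varphi(|\nabla|/K)$ on $\R^3$. We apply this, through a dyadic decomposition, to
\[
C_M(t)=\rho_M^2\frac{\cos t\Lambda}{\Lambda^2},\qquad S_M(t)=\rho_M^2\frac{\sin t\Lambda}{\Lambda},\qquad\widetilde S_M(t)=\rho_M^2\frac{\cos t\Lambda}{\Lambda}.
\]
For $|t|\lesssim M^{-\delta}$ their kernels are Fourier integrals in $t$, with densities satisfying
\begin{equation}\label{eq:density}
\|\widehat C_M\|_{L^1_\omega}\prec r_*^{-1},\qquad|\widehat S_M|+|\widehat{\widetilde S}_M|\prec r_*^{-1}\ip{\omega/M}^{-2},\qquad r_*=r+M^{-2}.
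\end{equation}
(For $r\le M^{-2}$, multiply by a cutoff in time and use \eqref{eq:kernel}.) The differences with the Euclidean kernels obey \eqref{eq:density} with $r^{-1/2}$ in place of $r_*^{-1}$. Here the Euclidean kernels carry the factor $1-\rho(|\nabla|)$, which is allowed since $\rho(\Lambda)=0$. Further smooth frequency cutoffs may be inserted.

\subsection{Gaussian measures}

Let $g,g'$ be independent standard Gaussian vectors. We use the following dimension-free facts for functions with values in a Banach space; see \cite{dG,P}.
\begin{itemize}
\item[(G1)] On polynomials of bounded degree all $L^p$ norms are equivalent and the chaos projections are bounded. A homogeneous chaos has norm comparable to that of its decoupled version.
\item[(G2)] If a centred Gaussian vector $\tilde g$ has covariance at most $A^2\,\mathrm{Id}$, then $\|\mathcal L\tilde g\|_{L^p}\le A\|\mathcal Lg\|_{L^p}$ for every linear map $\mathcal L$.
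\item[(G3)] (Pisier's inequality) $\|F(g)-\E F(g)\|_{L^p}\lesssim\|DF(g)g'\|_{L^p}$.
\item[(G4)] Let $\mathsf T(i,j,a,b)$ have Hilbert--Schmidt norm at most $M^C$. Up to a negligible term, the operator norm of the matrix $\sum_{a,b}\mathsf T(i,j,a,b)g_ag'_b$ is $\prec$ the largest operator norm of the flattenings $(iab|j)$, $(i|jab)$, $(ia|jb)$, $(ib|ja)$. For $\sum_a\mathsf T(i,j,a)g_a$ the same holds with $(ia|j)$ and $(i|ja)$.
\end{itemize}
Fact (G4) is the iterated non-commutative Khintchine inequality \cite{HaP} in a Schatten class of large exponent.

Let $Q$ have degree $d$. By (G1), $D^jQ(g)$ evaluated on $j\ge1$ independent Gaussian vectors has norm $\lesssim\|Q-\E Q\|_{L^2}$. Correlating these vectors with a fixed direction $h$ gives, for $A\ge1$,
\begin{equation}\label{eq:shift}
\Big\|\sup_{|h|\le A}\|Q(g+h)-Q(g)\|\Big\|_{L^2}\lesssim A^d\|Q-\E Q\|_{L^2}.
\end{equation}

\section{The Anderson $\Phi^4_3$ measure}\label{sec:measure}

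\subsection{A variational coupling with the free field}\label{sec:coupling}

For real $s\ge1$ put $J_s=(\partial_sG_s)^{1/2}$. Then $J_s^2=s^{-3}\varphi(\Lambda/s)$ with $\varphi$ smooth and compactly supported, and $G_1=0$. Given a cylindrical Brownian motion $\mathsf B$, define
\[
W_t=\int_1^tJ_s\,d\mathsf B_s,\qquad Y_t=\int_1^tJ_s^2\,\w{W_s^3}\,ds,\qquad\Theta_t=W_t-\lambda Y_t .
\]
Let $W'$ be an independent copy of $W$ and put $\bW_t=(W_t,\Lambda W'_t)$. We denote the underlying probability by $\PP_0$, and we let $\PP_N$ be the probability proportional to $e^{-V_N(W_N)}\PP_0$. Under $\PP_N$ the law of $\bW_N$ is $\bnu_N$.

Let $\tri u$ be the best constant in the inequality
\begin{equation}\label{eq:tri}
\Big|\int ug_1g_2g_3\Big|\le\tri u\sum_{\rm cyclic}\|g_1\|_{\cH^{1/2}}\|g_2\|_{L^4}\|g_3\|_{L^4}.
\end{equation}
Estimating the finite differences of $g_1g_2g_3$ in $L^1$ shows that $\tri u\lesssim_s\|u\|_{\mathcal C^{-s}}$ for all $s<1/2$.

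\begin{lemma}\label{lem:stoch}
Under $\PP_0$, for $1\le s\le t\le2M$,
\[
\|W_t\|_{L^\infty}\prec t^{1/2},\qquad\|Y_t-Y_s\|_{L^\infty}\prec s^{-1/2},\qquad\int_1^t\|J_s\w{W_s^3}\|^2ds\prec t,
\]
\[
\|Y_t\|_{\cH^{1/2}}+\tri{W_t}+\sup_g\frac{|\int\w{W_t^2}g^2|}{\|g\|_{\cH^1}\|g\|}+\|\w{W_t^2}Y_t\|_{\cH^{-1}}+\|\gamma_tW_t\|_{\cH^{-1}}\prec1 .
\]
\end{lemma}

\begin{proof}
The first line and the bound in $\cH^{1/2}$ follow from $G_t(x,x)\lesssim t$ and $\|J_s^2\|_{L^p\to L^p}\lesssim s^{-3}$.

By \eqref{eq:kernel}, the usual Littlewood--Paley blocks satisfy
\[
\|\Delta_jW_t\|_{L^\infty}\prec\min(2^j,t)^{1/2},\qquad\|\Delta_j(\psi^2\w{W_t^2})\|_{L^\infty}\prec\min(2^j,t).
\]
The first bound controls $\tri{W_t}$. The second shows that $\psi^2\w{W_t^2}$ has norm $\prec1$ in the dual of $W^{1,1}$, and we test it against $(g/\psi)^2$.

Next, Wick's formula gives
\[
\w{W_t^2}(x)\,\w{W_s^3}(y)=\w{W_t^2(x)W_s^3(y)}+6G_s(x,y)\w{W_t(x)W_s^2(y)}+6G_s(x,y)^2W_s(y).
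\]
We integrate against $J_s^2(x,y)\,dy\,ds$. The kernel $J_s^2G_s^j$ has mass $\lesssim s^{j-3}$ and is localized at scale $1/s$. So, before symmetrization (which only decreases the variance), the three terms have covariance kernels $\prec(r+1/t)^{-2}$, $(r+1/t)^{-1}$ and $(r+1/t)^{-1}$. The covariance kernel of $\gamma_tW_t$ is $\prec(r+1/t)^{-1}$, since $|\gamma_t|\lesssim\log M$. Pairing these kernels with $\HH^{-1}(x,y)\lesssim1/r$ gives the bounds in $\cH^{-1}$.
\end{proof}

Let $N\in\{M,2M\}$ and $\bX=(\bW_M,\bW_N-\bW_M)$. Under $\PP_0$ this is a finite-dimensional Gaussian vector, whose Cameron--Martin norm we denote by $|\cdot|$. Let $\bT$ be the vector obtained from $\bX$ on replacing $W$ by $\Theta$.

\begin{proposition}\label{prop:coupling}
Under $\PP_N$ one has $|\bX|\prec M^C$. Let $\eps>0$ and let $F$ be measurable. If $\sup_{|h|\le M^\eps}F(\bT+h)\le A$ with $\PP_0$-probability at least $1/2$, then $F(\bX)\le A$ w.o.p. under $\PP_N$.
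\end{proposition}

\begin{proof}
For bounded $f$, the Bou\'e--Dupuis formula \cite{BD,U} expresses $-\log\E_0e^{f(\bX)-V_N(W_N)}$ as an infimum over adapted drifts. The cost of a drift is the expectation of $V_N-f$ at the shifted process, plus half the expected squared $L^2$ norm of the drift.

Write the drift of $\mathsf B$ as $-\lambda J_s\w{W_s^3}+v_s$ and put $g=\int_1^NJ_sv_s\,ds$. Let $v'$ be the drift for $W'$ and put $\mathsf n^2=\int\|v_s\|^2+\|v'_s\|^2ds$. The shifted value of $\bX$ is $\bT+h$ with $|h|\le\mathsf n$, and $\|g\|_{\cH^1}\le\mathsf n$. Since $\w{W_s^3}$ is a martingale, the cross term in the squared norm of the drift contributes $-\lambda\E_0\ip{\w{W_N^3},g}$. Up to a constant independent of $f,v,v'$, the cost is therefore
\[
\E_0\Big[\mathcal R(g)+\tfrac12\mathsf n^2-f(\bT+h)\Big],\qquad\mathcal R(g)=V_N(\Theta_N+g)-V_N(\Theta_N)-\lambda\ip{\w{W_N^3},g}.
\]
Put $\mathsf a=\|g\|_{\cH^1}$ and $\mathsf b=\|g\|_{L^4}$, so that $\|g\|_{\cH^{1/2}}\le(\mathsf{ab})^{1/2}$. We expand $\mathcal R$ and apply Lemma \ref{lem:stoch}, using \eqref{eq:tri} for the terms $WY^2g$, $WYg^2$ and $Wg^3$. This gives
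\[
\mathcal R(g)\ge\tfrac\lambda4\mathsf b^4-R_0(1+\mathsf a+\mathsf{ab}+\mathsf a^{1/2}\mathsf b^{5/2}+\mathsf b^3)\ge-\tfrac14\mathsf a^2-R_1,
\]
where $R_0,R_1\prec1$ do not depend on $g$. For $f=0$, the choice $v=v'=0$ has cost zero. Hence
\[
\log\E_Ne^{f(\bX)}\le\E_0R_1+\E_0\sup_h\Big(f(\bT+h)-\tfrac14|h|^2\Big).
\]
Truncations of $f=|\cdot|$ give the first claim. The choice $f=\frac14M^{2\eps}1_{\{F>A\}}$ gives $\log\PP_N(F>A)\le\E_0R_1-\frac18M^{2\eps}$.
\end{proof}

The next result reduces estimates under the Gibbs measure to Gaussian ones.

\begin{proposition}\label{prop:transfer}
Let $Q$ be a polynomial of degree $d$ in $\bX$, with values in a Banach space, and let $\|Q\|_0$ be its norm in $L^2(\PP_0)$. Under $\PP_N$:
\begin{enumerate}
\item if $d\le3$, then $Q\prec\|Q\|_0$;
\item if $d=4$, then $Q-\E_0Q(\bT)\prec\|Q-\E_0Q\|_0$;
\item if $d\le5$, then $Q\prec M^{1/2}\|Q\|_0$.
\end{enumerate}
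The same bounds hold for $Q(\bT)$ under $\PP_0$.
\end{proposition}

\begin{proof}
We work in coordinates which are orthonormal for $|\cdot|$. The vector $\bT$ is odd in the noise, and $|\bT-\bX|\prec M^{1/2}$. Its Malliavin derivative has operator norm $\prec1$, because $\int_1^Ns^{-3}\|\w{W_s^2}\|_{L^\infty}^2ds\prec1$. Its covariance is the identity plus that of $\bT-\bX$. Since $\|J_s\|_{HS}\lesssim1$ and $\|G_s^3\|\prec1$, the latter has squared Hilbert--Schmidt norm
\[
\lesssim\iint_{s<s'}\|J_s\circ G_s^3\circ J_{s'}\|_{HS}^2\,ds\,ds'\prec\iint_{1<s<s'<N}(s')^{-3}ds\,ds'\prec1 .
\]
By (G3) and (G2),
\[
\|Q(\bT)-\E_0Q(\bT)\|_{L^p}\prec\|DQ(\bT)\bX'\|_{L^{2p}},
\]
where $\bX'$ is an independent Gaussian copy of $\bX$. The map $DQ(\cdot)\bX'$ is a polynomial of degree $d-1$ with values in an $L^{2p}$ space, and its Gaussian norm is $\lesssim\|Q-\E_0Q\|_0$. So the bounds for $Q(\bT)$ follow by induction on $d$, once we control the mean.

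For $d\le3$ the mean only involves the covariance. Thus $\E_0Q(\bT)=\E_0[Q(\bX)(1+q_2(\bX))]$, with $q_2$ a scalar second chaos of norm $\prec1$. For $d\le5$ we may replace $Q$ by its even part. We integrate $DQ(\cdot)(\bT-\bX)$ along the segment from $\bX$ to $\bT$, on which the bounds above are uniform. The case $d=3$ gives $\E_0Q(\bT)\prec M^{1/2}\|Q\|_0$.

Finally, $x\mapsto(Q(x+h)-Q(x))_{|h|\le M^\eps}$ is a polynomial of degree $d-1$ with values in a space of bounded functions. By \eqref{eq:shift}, the bounds hold for $Q(\bT+h)$, uniformly in $h$, with a loss $M^{5\eps}$. Proposition \ref{prop:coupling} concludes the proof.
\end{proof}

\subsection{Integration of one scale}

Write $W=W_M$, $Z=W_{2M}-W_M$, and $\jump A=A_{2M}-A_M$ for any quantity depending on the truncation. The Gaussian covariance of $Z$ is $\Gamma=\jump G$, and $|\Gamma(x,y)|\lesssim M(1+Mr)^{-n}$. Let $\E_W$ be the conditional expectation given $W$ under $\PP_{2M}$. We define
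\[
U(W)=-\log\E_0\big[e^{-V_{2M}(W+Z)}\,\big|\,W\big]-V_M(W)-\text{const},\qquad F=\cN_{2M}(W+Z)-\cN_M(W),
\]
with the constant chosen so that $\E_0U(\Theta_M)=0$. The gradient $\bar F=\nabla U$ is the projection of $\E_WF$ on $E_M$.

We also put $\Sigma=\jump\gamma-6\lambda^2\jump{G^3}$. By the definition of $\gamma_M$, for $0\le s,s'<1/2$,
\begin{equation}\label{eq:Sigma}
|\ip{f,\Sigma g}|=3\lambda^2\Big|\iint\jump{G^3}(x,y)(f(x)-f(y))(g(x)-g(y))\Big|\lesssim M^{-s-s'}\|f\|_{\cH^s}\|g\|_{\cH^{s'}} .
\end{equation}

\begin{proposition}\label{prop:step}
Under both $\PP_M$ and $\PP_{2M}$,
\[
|U|+\|\bar F\|_{\cH^{-1}}\prec M^{-1/12},\qquad\|\bar F\|_{\cH^{-1/2}}+\|\nabla^2U\|_{L^2\to L^2}\prec1 .
\]
Under $\PP_{2M}$, if $w\in E_M$ is a function of $\bW_M$ and $\|w\|\le1$, then $\ip{F-\bar F,w}\prec1$.
\end{proposition}

\begin{proof}
We have $\nabla^2V_{2M}\gtrsim-M$ and $\Gamma\le4M^{-2}$. So, for every $W$, the conditional law of $Z$ is log-concave, with Hessian at least $\frac12\Gamma^{-1}$. The Bakry--\'Emery criterion \cite{BGL} gives, for the conditional norms,
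\begin{equation}\label{eq:BE}
\|A-\E_WA\|_{L^p}\lesssim_p\big\|\,\|\Gamma^{1/2}\nabla_ZA\|\,\big\|_{L^p}.
\end{equation}
Convexity also shows that $\bar F$ and $\nabla^2U$ are bounded by polynomials in $M$ and $\|W\|_{L^\infty}$.

Suppose that $\|W\|_{L^\infty}\le M^{1/2+\eps}$, and write $O^*(A)$ for a bound $M^{C\eps}A$ in all conditional moments, uniform in $x$. Let $\cN=\cN_{2M}(W+Z)$. Gaussian integration by parts reads
\begin{equation}\label{eq:ibp}
\E_W[Z(x)A]=\E_W[(\Gamma\nabla_ZA)(x)]-\E_W[A\,(\Gamma\cN)(x)].
\end{equation}
By \eqref{eq:BE}, $Z-\E_WZ=O^*(M^{1/2})$. Taking $A=1$, we see that $y=\|\E_WZ\|_{L^\infty}$ satisfies $y\lesssim M^{-2}(M^{1/2+C\eps}+y)^3$. It vanishes for $W=0$. By continuity along the segment from $0$ to $W$, we get $y=O^*(M^{-1/2})$.

Thus $Z=O^*(M^{1/2})$ and $\Gamma\cN=O^*(M^{-1/2})$. By \eqref{eq:ibp} and induction, the $\E_W$-expectation of a product of $j$ values of $Z$ differs from the Gaussian one by $O^*(M^{j/2-1})$. We insert this into the identity $\E_W\w{Z^j}(x)=-\E_W[\w{Z^{j-1}}(x)(\Gamma\cN)(x)]$, where the Wick powers of $Z$ refer to $\Gamma$. With $(c_1,c_2,c_3)=(1,3,6)$ we obtain
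\[
\E_W\w{Z^j}=-c_j\lambda\,\Gamma^j\w{W^{4-j}}+O^*(M^{j/2-2}).
\]
Since $F=\lambda(3\w{W^2}Z+3W\w{Z^2}+\w{Z^3})+\jump\gamma W+\gamma_{2M}Z$, this gives $\E_WF=F_2(W)+O^*(M^{-1/2})$, where
\[
F_2=-\lambda^2\big(3\w{W^2}\,\Gamma\w{W^3}+9W\,\Gamma^2\w{W^2}+6\Gamma^3W\big)+\jump\gamma W .
\]

We have $\nabla_Z\ip{F,w}=(3\lambda\w{(W+Z)^2}+\gamma_{2M})w$. So \eqref{eq:BE} gives $\ip{F-\bar F,w}=O^*(\|w\|)$. The Hessian of $U$ is multiplication by $3\lambda\E_W(2WZ+\w{Z^2})+\jump\gamma=O^*(1)$, minus the conditional covariance of $F$. By Proposition \ref{prop:transfer}, our assumption on $W$ holds w.o.p. under both measures. This proves the last assertion and the bound on $\nabla^2U$.

We now expand $F_2$ in Wick monomials. Its linear part is exactly $\Sigma W$, because $18\Gamma G_M^2+18\Gamma^2G_M+6\Gamma^3=6\jump{G^3}$. Its cubic and quintic parts have kernels localized at scale $1/M$, of mass $O(M^{-1})$ and $O(M^{-2})$. By \eqref{eq:kernel}, their covariance operators have norm $\prec M^{-2}$. We project $F_2$ on $E_M$ and use $\dim E_K\lesssim K^3$, together with \eqref{eq:Sigma} for the linear part. Under $\PP_0$ this gives
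\[
\|F_2\|_{\cH^{-1/2}}\prec1,\qquad\|F_2\|_{\cH^{-1}}\prec M^{-1/2}.
\]
For $|h|\le M^\eps$ and $1\le L\le M$, write $\Theta_M+h=W+(h-\lambda Y_L)-\lambda(Y_M-Y_L)$. The second term has Cameron--Martin norm $\prec M^\eps L^{1/2}$, and we apply \eqref{eq:shift} to it. The third is $\prec L^{-1/2}$ in $L^\infty$, and $F_2$ is $M^{C\eps}$-Lipschitz from $L^\infty$ to $L^2$ on the relevant set. So, w.o.p. and uniformly in $h$,
\[
\|\bar F(\Theta_M+h)\|_{\cH^{-1}}\le M^{C\eps}(L^{5/2}M^{-1/2}+L^{-1/2}).
\]
We take $L=M^{1/6}$. With $L=1$, the same argument gives the bound $M^{C\eps}$ in $\cH^{-1/2}$. Finally, (G3) and the bound on the derivative of $\bT$ give $U(\Theta_M)\prec M^{-1/12}$. The gradient bound extends this to $U(\Theta_M+h)$, with a loss $M^{C\eps}$. We conclude by Proposition \ref{prop:coupling}.
\end{proof}

\subsection{Construction of the measure}\label{sec:limit}

\begin{proof}[Proof of Proposition \ref{prop:measure}]
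Let $\mathcal F_M$ be generated by the $\bW_K$ with $K\le M$ dyadic. On $\mathcal F_M$, the density of $\PP_{2M}$ with respect to $\PP_M$ is proportional to $e^{-U}$. By Proposition \ref{prop:step}, it equals $1+O(M^{-c})$ on a set which is overwhelming for both measures. Summing over scales and using Kolmogorov's theorem, we obtain a law $\PP$ for the sequence $(\bW_M)$ such that
\begin{equation}\label{eq:P}
|\PP(A)-\PP_M(A)|\lesssim_nM^{-c}\,\PP_M(A)+M^{-n},\qquad A\in\mathcal F_M .
\end{equation}
In particular $\PP$, $\PP_M$ and $\PP_{2M}$ have the same overwhelming events in $\mathcal F_M$. Proposition \ref{prop:transfer} gives $\|\bW_{2M}-\bW_M\|_{\mathcal S}\le M^{-\kappa/2}$ w.o.p. So $\bW_M$ converges $\PP$-almost surely to a limit $\bW_\infty$, and $\bnu_M$ converges weakly to its law $\bnu=\nu\otimes\mu^{\mathbb I}$.

Under $\PP_0$, the variables $\bW_M-\rho_M^2\bW_N$ with $M\le N/2$ are independent of $\bW_N$. Hence they are also independent of it under $\PP_N$, with the same law. They are supported on the disjoint sets of modes $M/2<\omega_k<M$. Letting $N\to\infty$, we see that \emph{the sequence $(\bW_M)$ has under $\PP$ the law of the sequence \eqref{eq:data}, with $\bu_0=\bW_\infty$}.

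Consider $Q_M=\int\w{W_M^4}$. We have $\|Q_M\|_0^2=24\iint G_M^4\approx M$. By Lemma \ref{lem:stoch},
\[
\E_0Q_M(\bT)=-4\lambda\E_0\ip{\w{W_M^3},Y_M}+O(M^{1/2+\eps})=-6\lambda\iint G_M^4+O(M^{1/2+\eps}).
\]
By Proposition \ref{prop:transfer}, $Q_M$ is w.o.p. within $M^{1/2+\eps}$ of this value under $\PP$. Under $\PP_0$ it is w.o.p. within $M^{1/2+\eps}$ of zero. The conditional law of $(\bW_M)$ given $\bW_\infty$ is the same for both measures, so $\nu\perp\mu^{\HH}$.

If $\nu$ were Gaussian, then $W_M$ would be a centred Gaussian vector under $\PP$, and $\E Q_M=3\int(\E\w{W_M^2})^2\ge0$. But a Gaussian polynomial of degree four which lies in an interval with probability close to one has its mean within a constant times the length of that interval. This is a contradiction.
\end{proof}

\section{Local-in-time estimates}\label{sec:local}

In this section we work under $\bnu_M$ and mostly drop the index $M$. In the coordinates $\bu=\rho_M(q,p)$, equation \eqref{eq:M} is Hamiltonian, with
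\[
\cE_M=\tfrac12\|p\|^2+\tfrac12\|\Lambda q\|^2+V_M(\rho_Mq),\qquad\{f,g\}=\ip{\nabla_qf,\nabla_pg}-\ip{\nabla_pf,\nabla_qg}.
\]
\emph{All distances and derivatives on phase space refer to the norm of $(q,p)$ in $\cH^{1/2}\times\cH^{-1/2}$.} Then $|\{f,g\}|\le\|df\|\|dg\|$. Since $\Phi_t$ is symplectic, $\|(D\Phi_t)^{-1}\|=\|D\Phi_t\|$.

Put $b=\frac12-\frac1{\log M}$. Let $\cX$ be the range of the map
\[
\iota:H^b(\R;E_M\otimes\mathbb C)\ni a\longmapsto\rho_M\Lambda^{-1/2}\operatorname{Re}(e^{-it\Lambda}a(t)),
\]
with the quotient norm. We identify $\cX^*$ through the space-time integral. For bounded intervals $I$ of length at least $1/M$,
\begin{equation}\label{eq:X1}
\|1_Iw\|_\cX+|I|^{-1/2}\|w\|_{L^2(I;\cH^{1/2})}+\|w\|_{L^4(I\times\T)}\prec\|w\|_\cX .
\end{equation}
If $\ddot q+\HH q=\rho_Mf$ on $I$, then
\begin{equation}\label{eq:X2}
\|1_I\rho_Mq\|_\cX+\sup_I\|(q,\dot q)\|\prec\inf_I\|(q,\dot q)\|+\|1_If\|_{\cX^*}.
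\end{equation}
These are the usual estimates for Bourgain spaces. They follow from the boundedness of $1_I$ on $H^b(\R)$ and the embeddings $H^b\subset L^{\log M}$ and $H^{1-b}\subset L^\infty$, whose constants are powers of $\log M$. For the $L^4$ bound, apply Theorem \ref{thm:linear} and the Cauchy--Schwarz inequality to the time frequencies of $a$ below $M^8$, and the Sobolev and Bernstein inequalities to the others.

\subsection{The Wick square as an operator}

Let $\tau$ be a dyadic number comparable to a small negative power of $M$, and put
\[
I=[0,\tau],\qquad L=\tau^{-40},\qquad P=1-\rho_L .
\]
Let $\Pi$ be the orthogonal projection of $L^2(I\times\T)$ on the functions which are step functions in time, with step $\tau^3$, and trigonometric polynomials of degree at most $\tau^{-3}$ in space. We identify a function $\mathsf V$ on $I\times\T$ with the form $\int_I\int\mathsf Vww'$ on $\cX$, and we put $\cZ_uw=\Pi(u\,Pw)$.

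\begin{proposition}\label{prop:potential}
Let $u$ solve \eqref{eq:M} with data of law $\bnu_M$. For every $\eps>0$, w.o.p., for all $w,w'\in\cX$,
\begin{align}
\Big|\int_I\int\w{u^2}ww'\Big|&\le M^\eps\tau^{1/3}\|w\|_\cX\|w'\|_\cX,\label{eq:pot1}\\
\Big|\int_I\int\w{u^2}\,Pw\,Pw'\Big|&\le M^\eps\big(\tau^{4/3}\|w\|_\cX+\|\cZ_uw\|\big)\|w'\|_\cX .\label{eq:pot2}
\end{align}
\end{proposition}

The point of \eqref{eq:pot2} is that $\tau^{4/3}$ remains small after summation over $1/\tau$ intervals.

\begin{proof}
\emph{Step 1: Gaussian data.} Let $z=\sum_ag_az_a$ be the solution of $\partial_t^2z+\HH z=0$ with data $\bW_M$, under $\PP_0$. Its covariance is $C(t-s,x,y)$. We claim that
\begin{equation}\label{eq:gauss}
\|\w{z^2}\|\prec\tau^{1/3},\qquad\|\cZ_z\|\prec\tau^{1/2},\qquad\|P\w{z^2}P-2\cZ_z^*\cZ_z\|\prec\tau^{3/2}.
\end{equation}
The operator $\iota\iota^*$ has kernel $\mathsf k(t-s)\widetilde S(t-s,x,y)$, where $\hat{\mathsf k}=\ip\omega^{-2b}$. Note that $\mathsf k\in L^2$ and $\int_{|t|\le\tau}|\mathsf k|\prec\tau$. By \eqref{eq:density}, the kernel $\mathsf k\widetilde SC^j$ is, for $|t|\le\tau$, a Fourier integral with density $\prec r_*^{-1-j}$ uniformly in $\omega$. By Plancherel's theorem and Schur's test, a kernel whose density is bounded by $\mathsf h(r)$ has norm $\lesssim\int\mathsf h\,dy$ on $L^2(I\times\T)$.

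We apply (G1) and (G4) to the tensor $\mathsf T(w,w',a,b)=\int_I\int ww'z_az_b$. The flattening $(w'ab|w)$ maps $w$ to a vector whose squared norm is the quadratic form of $\mathsf k\widetilde SC^2$ at $1_Iw$. This is $\prec\|1_Iw\|_{L^2}^2$. So this flattening has norm $\prec\tau^{1/2}$, and $\prec L^{-1/2}$ after composition with $P$.

The flattenings $(wa|w'b)$ and $(wb|w'a)$ equal $\cA^*\cA$, where $\cA$ maps $w\otimes a$ to $1_Iwz_a\in L^2$. The kernel of $\cA\cA^*$ is $\mathsf k\widetilde SC$. We show that
\begin{equation}\label{eq:A}
\|\cA\|^2\prec\tau^{1/3},\qquad\|\cA P\|^2\prec\tau,\qquad\|(1-\Pi)\cA P\|^2\prec\tau^{3/2}.
\end{equation}
The part of $\widetilde S$ at frequencies below $\tau^{-1/3}$ is $O(\tau^{-2/3})$ pointwise, so it contributes $\prec\tau\cdot\tau^{-2/3}$. The rest is negligible for $r\ge M^\eps\tau^{1/3}$, and we integrate $r^{-2}$ over the complement. This proves the first bound. For the second, the kernel of $P^2\widetilde S$ is negligible for $r\ge M^\eps\tau$.

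For the third, we replace $P^2\widetilde S$ and $C$ by the Euclidean kernels. By Proposition \ref{prop:hadamard}, the error is $\prec\int_{r\le\tau}r^{-3/2}dy\approx\tau^{3/2}$. After periodization, which costs a negligible error, we are left with a Fourier multiplier $\mathsf m(\omega,n)\ge0$. It is a convolution in the spatial frequency $n'\in\R^3$. In the bipolar coordinates $s=|n'|$, $s'=|n-n'|$, we have $dn'=2\pi ss'|n|^{-1}ds\,ds'$, and therefore
\[
\mathsf m(\omega,n)\lesssim\sum_{\pm,\pm}\int_{1/2}^M\frac{ds}s\,\frac1{|n|}\int_{|s'-s|\le|n|,\ 0\le s'\le M}\ip{\omega\pm s\pm s'}^{-2b}ds' .
\]
This is $\prec\ip n^{-1}$. Suppose that $|\omega|\ge4\ip n$. If the two signs differ, or if $s\le|\omega|/8$, then $|\omega\pm s\pm s'|\gtrsim|\omega|$. Otherwise $1/s\lesssim1/|\omega|$, and we integrate in $s$ with $s'-s$ fixed. Hence $\mathsf m\prec(1+|\omega|+|n|)^{-1/2}$. Since $1-\Pi$ has norm $\lesssim\tau^{3/4}$ from $H^{1/4}$ to $L^2$, \eqref{eq:A} follows. This also proves the first bound in \eqref{eq:gauss}.

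Let $e$ run over the natural orthonormal basis of the range of $\Pi$. It has $O(\tau^{-11})$ elements, each of size $O(\tau^{-3/2})$ in $L^\infty$. The matrices $\mathsf M_e(w,a)=\int_I\int e\,z_aPw$ satisfy
\[
\|\mathsf M_e\|\lesssim\tau^{-3/2}L^{-1/2}\le\tau^{18},\qquad\|\mathsf M_e\|_{HS}\le\|\cA\|\prec1 .
\]
The two flattenings of $\cZ_z$ have norms at most $\|\cA P\|$ and $(\sum_e\|\mathsf M_e\|^2)^{1/2}$. This gives the second bound in \eqref{eq:gauss}.

The mean of $2\cZ_z^*\cZ_z$ is $O(\tau^{25})$. Its second chaos has the tensor $\mathsf T_1+\mathsf T_2$, where $\mathsf T_1=\sum_e\mathsf M_e(w,a)\mathsf M_e(w',b)$ and $\mathsf T_2$ is obtained by exchanging $a$ and $b$. In the flattening $(wa|w'b)$, the tensor $P\mathsf TP-\mathsf T_1$ equals $(\cA P)^*(1-\Pi)\cA P$. The other three flattenings of $\mathsf T_1$ are at most $\sum_e\|\mathsf M_e\|\|\mathsf M_e\|_{HS}\prec\tau^7$. The symmetric statements hold for $\mathsf T_2$. So (G4) completes the proof of \eqref{eq:gauss}.

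\emph{Step 2: reduction to a fixed time.} Now let the data have law $\bnu_M$, and let $z$ be the linear solution with the same data. By Proposition \ref{prop:transfer}, \eqref{eq:gauss} still holds. Differentiating in $s$ the linear solution which has data $\bu(s)$ at time $s$, we get
\begin{equation}\label{eq:duhamel}
u(t)-z(t)=-\int_0^tS(t-s)\cN(u(s))\,ds,\qquad u(t)^2-z(t)^2=-2\int_0^tQ(t-s;\bu(s))\,ds,
\end{equation}
where $Q(t;\bu(0))=z(t)\cdot S(t)\cN(u(0))$ is a polynomial of degree four in the data. Define $\|\mathsf V\|_*=\|\mathsf V\|+\tau^{-1/3}\|P\mathsf VP\|$. We will show that, for each $s\in I$,
\begin{equation}\label{eq:goal}
\|\cZ_{S(\cdot-s)\cN(u(s))}\|\prec\tau^{1/2},\qquad\|Q\|_*\prec1 .
\end{equation}
Time translations and cutoffs are bounded on $\cX$, and $\bu(s)$ has law $\bnu_M$. So \eqref{eq:duhamel} and \eqref{eq:goal} give $\|\cZ_u-\cZ_z\|\prec\tau^{3/2}$ and $\|u^2-z^2\|_*\prec\tau$. Together with \eqref{eq:gauss}, this proves the proposition.

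\emph{Step 3: the force is dominated by white noise.} Let $\mathcal L$ be a linear map into a Banach space and let $\zeta$ be a white noise. Then
\begin{equation}\label{eq:dom}
\|\mathcal L(W^{(1)}W^{(2)}W^{(3)})\|_0+\|\mathcal L(\gamma W)\|_0\prec\|\mathcal L\zeta\|_0
\end{equation}
for independent copies $W^{(i)}$ of $W=W_M$. Indeed, split each copy into its independent dyadic increments, and sort the terms by the largest scale $K$. We get $O(\log M)$ terms. Each is an increment with covariance $\lesssim K^{-2}$, multiplied by an independent function of size $\prec K$ in $L^\infty$. So (G2) applies conditionally. It applies directly to $\gamma W$.

The field $S(t-s)\zeta$ is one of two independent summands of a Gaussian copy of $z$. Hence (G1), \eqref{eq:dom}, \eqref{eq:gauss} and Proposition \ref{prop:transfer} give the first bound in \eqref{eq:goal}.

\emph{Step 4: the polynomial $Q$.} Under $\PP_0$,
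\[
Q-\E_0Q=\lambda\w{z\cdot S(W^3)}+\w{z\cdot S(\gamma W)}+3\lambda\int C(t,\cdot,y)S(t,\cdot,y)\w{W^2}(y)\,dy .
\]
By decoupling and \eqref{eq:dom}, the first two terms are bounded in $\|\cdot\|_*$ by the product of two independent copies of $z$. By \eqref{eq:gauss}, they are $\prec1$. In view of Proposition \ref{prop:transfer}, it remains to bound the third term and the mean $\E_0Q(\bT)$.

Let $\chi_\tau$ be a smooth cutoff at scale $\tau$, equal to $1$ on $I$. If $\|\chi_\tau\mathsf V\|_{L^\infty}\le M^C$, then
\begin{equation}\label{eq:FL}
\|\mathsf V\|_*\prec1+\sup_{\omega,x}|\widehat{\chi_\tau\mathsf V}(\omega,x)|,
\end{equation}
where the Fourier transform is in time. Indeed, the time frequencies of $1_Iw$ above a large power of $M$ contribute at most $\tau$ to the form. The remaining part of $\widehat{1_Iw}$ has norm $\prec\|1_Iw\|_{H^b_tL^2_x}\prec\|w\|_\cX$ in $L^2_xL^1_\omega$. For $Pw$ this bound improves by the factor $\tau^{1/2}+L^{-1/2}$.

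By \eqref{eq:density}, the Fourier transform of $\chi_\tau$ times the third term has variance
\[
\prec\iint r_*(x,y)^{-2}\,r_*(x,y')^{-2}\,G(y,y')^2\,dy\,dy'\prec1 .
\]
It decays rapidly for $|\omega|\ge M^2$. So \eqref{eq:FL} bounds the third term.

For the mean, we claim that for deterministic $f,g$
\begin{equation}\label{eq:mean}
|\E_0\ip{\Theta,f}\ip{\cN(\Theta),g}|\prec\|f\|_{\cH^{-2}}\|g\|.
\end{equation}
Proposition \ref{prop:transfer} and \eqref{eq:kernel} give $\ip{\cN(\Theta),g}\prec\|g\|$ and $\|\cN'(\Theta)g\|_{\cH^{-1}}\prec\|g\|$, where $\cN'(u)=3\lambda\w{u^2}+\gamma$. Also $\ip{Y,f}\prec\int\|J_s^2f\|ds\prec\|f\|_{\cH^{-2}}$, which settles the contribution of $Y$ to $\ip{\Theta,f}$. By integration by parts, the contribution of $W$ is
\[
\E_0\ip{\cN'(\Theta)g,Gf-\lambda Y'},\qquad Y'=3\int_1^MJ_s^2(\w{W_s^2}\,G_sf)\,ds .
\]
Here $\E_0\cN'(\Theta)=\gamma+3\lambda^3\E_0Y^2\prec1$ pointwise, and $\|Y'\|_{\cH^1}\prec\|f\|_{\cH^{-2}}$. This proves \eqref{eq:mean}.

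Consequently $\E_0Q(\bT)(t,x)=\ip{\Lambda^{-2}\cos(t\Lambda)\delta_x,\mathsf AS(t)\delta_x}$ for an operator $\mathsf A$ on $E_M$ of norm $\prec1$. Theorem \ref{thm:linear} and Bernstein's inequality give $\|\pi_n\delta_x\|\prec n$ for $n\le M$. Decomposing both vectors into spectral clusters, we bound the Fourier transform in \eqref{eq:FL}, up to a factor $M^\eps$, by
\[
\sum_{\pm,\pm}\ \sum_{n,n'\le M}n^{-1}\,\tau\ip{\tau(\omega\pm n\pm n')}^{-2}\prec1 .\qedhere
\]
\end{proof}

\subsection{Stability and Poisson brackets}

An \emph{observable} is a function $O(u)=\ip{u,f_k}$ or $O(u)=\ip{\w{u^2},e}$, where $e$ belongs to the real trigonometric basis of $L^2(\T)$. Its \emph{frequency} is $\omega_k$ in the first case and the degree of $e$ in the second. By H\"older's inequality for Schatten norms on $E_M$, $\|\Lambda^{-1/2}e\Lambda^{-1}\|_{HS}\lesssim\|\Lambda^{-1/2}\|_{S_6}\|\Lambda^{-1}\|_{S_3}\prec1$. So Proposition \ref{prop:transfer} gives, uniformly in $O$,
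\begin{equation}\label{eq:O}
|O|+\|dO\|+\|d^2O\|\prec1 .
\end{equation}
For a pair $\alpha=(I,O)$, where $I$ is an interval, put $g_\alpha=g^M_\alpha=\int_IO\circ\Phi^M_s\,ds$. For dyadic $\theta\le1$, let $\mathcal I(\theta,t)$ be the set of pairs with $I=[j\theta,(j+1)\theta]\subset[0,t]$ and frequency at most $1/\theta$. We define
\[
\cB_M(\theta,t)=\max_{\alpha,\beta\in\mathcal I(\theta,t)}|\{g_\alpha,g_\beta\}|,\qquad\cB_M(\theta,0)=0 .
\]
Given a small $\delta>0$, we let $\theta_M$ be the largest dyadic number not exceeding $M^{-\delta}$.

\begin{definition}
A point is \emph{$K$-tame on $[0,t]$} if, on the ball of radius $1/K$ around it, the derivatives of $\Phi_s$ of orders $1,2,3$ are bounded by $K$ for all $s\in[0,t]$.
\end{definition}

Points within distance $1/(2K)$ of a $K$-tame point are $2K$-tame.

\begin{proposition}\label{prop:criterion}
There is an absolute constant $C_0$ such that, for every small $\delta$ and every $T$, the following holds w.o.p., with $\theta=\theta_M$. One has $\sup_{0\le s\le\theta}\|D\Phi_s\|\le M^{\delta/4}$. Moreover, for every multiple $t\in[0,T]$ of $\theta$, the initial point is $(\theta^{-1}+\cB_M(\theta,t))^{C_0}$-tame on $[0,t+\theta]$.
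\end{proposition}

\begin{proof}
Take $\tau\approx\theta^{1/200}$. By invariance we may assume that Proposition \ref{prop:potential} holds on all the intervals $[j\tau,(j+1)\tau]\subset[0,T+1]$. We may also assume that $\tri u$ and the relevant quantities in \eqref{eq:O} are at most $M^\eps$ along the trajectory. The rest of the proof is deterministic.

Let $q$ solve the linearized equation $\ddot q+\HH q+\rho_M(\cN'(u)w)=0$, where $w=\rho_Mq$. By \eqref{eq:X2} and \eqref{eq:pot1}, the propagator over each interval of length $\tau$ has norm $\prec1$. This proves the first claim.

Let $J\subset[0,t]$ be an interval with endpoints in $\theta\mathbb Z$. Put
\[
\mathsf d=\inf_J\|(q,\dot q)\|,\qquad\mathsf n=\|1_Jw\|_\cX,\qquad\mathsf n_0=\|1_J\rho_Lw\|_\cX,\qquad\mathsf o=\max_\beta|dg_\beta(q(0),\dot q(0))|,
\]
where $\beta\in\mathcal I(\theta,t)$ runs over the pairs whose interval lies in $J$. By \eqref{eq:X2} and \eqref{eq:pot1}, $\sup_J\|(q,\dot q)\|\prec\mathsf d+\tau^{-1}\mathsf n$.

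The means of $\rho_Lw$ over the steps of length $\theta$ are bounded by $\theta^{-C}\mathsf o$. Interpolation and Poincar\'e's inequality on each step give
\[
\mathsf n_0\prec L\|\rho_Lw\|_{H^{1/2}(J;L^2)}\lesssim\theta^{-C}\mathsf o+L\theta^{1/2}\|\rho_L\dot w\|_{L^2(J;L^2)}\prec\theta^{-C}\mathsf o+L^{3/2}\theta^{1/2}(\mathsf d+\tau^{-1}\mathsf n).
\]
On each interval of length $\tau$ we have $\|\Pi(u1_Jw)\|\le\theta^{-C}\mathsf o$, and $\|\Pi(u1_J\rho_Lw)\|\prec\tau^{-5}\mathsf n_0$ by \eqref{eq:O}. We apply \eqref{eq:X2} to $Pq$, and sum \eqref{eq:pot1} and \eqref{eq:pot2} over the intervals. This gives
\[
\|1_JPw\|_\cX\prec\mathsf d+\tau^{1/3}\mathsf n+\tau^{-6}\mathsf n_0+\theta^{-C}\mathsf o .
\]
Since $\tau^{-7}L^{3/2}\theta^{1/2}\approx\tau^{33}$, the terms containing $\mathsf n$ can be absorbed. We obtain
\begin{equation}\label{eq:garding}
\sup_J\|(q,\dot q)\|\le\theta^{-C}(\mathsf d+\mathsf o).
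\end{equation}

We use \eqref{eq:garding} twice. First let $\alpha\in\mathcal I(\theta,t)$ have its interval starting at $t_\alpha$, and take as initial datum the Hamiltonian vector field of $g_\alpha$. At time $t_\alpha$ the solution is the Hamiltonian vector field of $\int_0^\theta O\circ\Phi_s\,ds$, which has norm $\prec1$. With $J=[0,t_\alpha]$ we have $\mathsf o\le\cB_M(\theta,t)$. Hence $\|dg_\alpha\|\le\theta^{-C}(1+\cB_M(\theta,t))$. Next we take an arbitrary initial datum and $J=[0,t]$, and add one short step. This gives
\[
\sup_{s\le t+\theta}\|D\Phi_s\|\le K_1:=\theta^{-C}(1+\cB_M(\theta,t)).
\]

The propagator between any two times in $[0,t+\theta]$ now has norm at most $K_1^2$. Splitting a forcing term into intervals of length $\tau$, we see that the inhomogeneous linearized equation satisfies \eqref{eq:X2} on $[0,t+\theta]$ with constant $K_1^C$. The difference $w$ between a nearby solution and $u$ solves that equation with forcing $-3\lambda uw^2-\lambda w^3$. By \eqref{eq:tri} and \eqref{eq:X1}, the corresponding multilinear maps from $\cX$ to $\cX^*$ have norm $\prec1$. So a contraction argument constructs $w$ as a bounded analytic function of the data, on a complex ball of radius $K_1^{-C}$. Cauchy's estimates complete the proof.
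\end{proof}

\section{Globalization and invariance}\label{sec:global}

\subsection{Comparison of two consecutive truncations}

We begin with a general fact on finite-dimensional Gibbs measures.

\begin{lemma}\label{lem:bracket}
Consider the probability measure proportional to $e^{-\cE}dq\,dp$. Let $0\le\chi\le1$ be locally Lipschitz, and let $g,U$ be smooth. Suppose that on $\{\chi>0\}$
\[
\|d\chi\|+\|dg\|+\|d^2g\|+|\{g,\cE\}|+\|dU\|+\|d^2U\|\prec K,\qquad U\prec\eta,
\]
with $K\ge1$. Then $\chi\{g,U\}\prec K^2\eta^{1/2}$.
\end{lemma}

\begin{proof}
Hamiltonian vector fields are divergence free, so
\[
\E[\varphi\{g,U\}]=\E\big[U(\varphi\{g,\cE\}-\{g,\varphi\})\big].
\]
Put $h=\chi\{g,U\}$ and $\varphi=\chi h^{p-1}$, with $p$ even. We get $\E h^p\le\E[Ah^{p-2}]$ with $A\prec K^4\eta$. H\"older's inequality gives the claim.
\end{proof}

We now work under $\PP_{2M}$, with $\bX=(\bW,\bZ)=(\bW_M,\bW_{2M}-\bW_M)$. Write $\bW=\rho_M(q_1,p_1)$ and $\bZ=\jump{\rho^2}^{1/2}(q_2,p_2)$, keeping only the modes on which these multipliers do not vanish. The law of $\bX$ is the Gibbs measure of
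\[
\cE=\tfrac12\sum_{i=1,2}(\|p_i\|^2+\|\Lambda q_i\|^2)+V_{2M}(W+Z).
\]
Let $(\bW(t),\bZ(t))$ be the corresponding stationary flow. The map $\bX\mapsto\bW+\bZ$ is $1$-Lipschitz and preserves Poisson brackets. Moreover
\begin{equation}\label{eq:extended}
\bW(t)+\bZ(t)=\Phi^{2M}_t(\bW+\bZ),\qquad\partial_t^2W+\HH W+\rho_M^2\cN_M(W)=-\rho_M^2F .
\end{equation}
The force $F$ is not small, but its modes are small after integration in time.

\begin{lemma}\label{lem:average}
Uniformly in $k$, one has $\sup_{0\le t\le T}|\int_0^t\ip{F(s),f_k}ds|\prec M^{-c}$.
\end{lemma}

\begin{proof}
Put $f=f_k$, $u=W+Z$ and $\tau=R/M$, where $R$ is a small power of $M$. Let $z_M$ and $z_{2M}$ be the linear solutions with data $\bW$ and $\bW+\bZ$. Define
\[
A(t)=\lambda\ip{\jump{\w{z^3}}(t),f},\qquad\Xi=\int_0^\tau(1-t/\tau)A(t)\,dt .
\]
The derivative of $\Xi$ along the flow is
\[
\dot\Xi=-A(0)+\frac1\tau\int_0^\tau A(t)\,dt-3\lambda\int_0^\tau(1-t/\tau)\big\langle\jump{\w{z^2}(t)\,S(t)}\cN_{2M}(u),f\big\rangle dt .
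\]
We expand the last term in Wick monomials. Since $S=-\partial_tC$, the double contraction equals
\[
6\lambda^2\int_0^\tau(1-t/\tau)\,\partial_t\ip{\jump{C^3}(t)u,f}\,dt=-6\lambda^2\ip{\jump{G^3}u,f}+\frac{6\lambda^2}\tau\int_0^\tau\ip{\jump{C^3}(t)u,f}\,dt .
\]
Call the sum of the other terms $\tau Q$. As $\ip{F,f}=A(0)+\ip{\jump\gamma u+\gamma_MZ,f}$, we obtain
\begin{equation}\label{eq:corrector}
\ip{F,f}=-\dot\Xi+\frac1\tau\int_0^\tau\Big(A(t)+6\lambda^2\ip{\jump{C^3}(t)u,f}\Big)dt+\ip{\Sigma u+\gamma_MZ,f}+\tau Q .
\end{equation}

We estimate the Gaussian norms of these terms. First, $\|\Xi\|_0\prec\tau$, and the third term has norm $\lesssim M^{-1/3}$ by \eqref{eq:Sigma}. Next, $\|\jump C(t,x,\cdot)\|\lesssim M^{-1/2}$, while Theorem \ref{thm:linear} gives $\|C_N(\cdot,x,\cdot)\|_{L^4}\prec\|G_N\delta_x\|_{\cH^{1/2}}\prec1$ for $N=M,2M$. Therefore
\[
\sup_x\frac1\tau\int_{-\tau}^\tau\int|\jump{C^3}(t,x,y)|\,dy\,dt\prec(M\tau)^{-1/2}=R^{-1/2}.
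\]
Since $\E_0A(t)A(s)=6\lambda^2\ip{f,\jump{C^3}(t-s)f}$, the second term of \eqref{eq:corrector} has norm $\prec R^{-1/4}$.

For $|t|\le\tau$, \eqref{eq:kernel} gives $|S_N|\lesssim R^CM^2(1+Mr)^{-10}$ and $|C_N|\lesssim R^C(r+1/M)^{-1}$. So the quintic, cubic and linear parts of $Q$ have kernels localized at scale $1/M$, of mass $\prec R^C/M$, $R^C$ and $R^C$ respectively. Hence $\|Q\|_0\prec R^C$.

We integrate \eqref{eq:corrector} in time and use stationarity and Proposition \ref{prop:transfer}. This gives the bound $R^{-1/4}+M^{-1/3}+R^CM^{-1/2}$.
\end{proof}

In the next two propositions $\delta$ is small, $\theta=\theta_M$, and $T$ is a bounded multiple of $\theta$ in the sense that $T\in\theta\mathbb N$ and $T\lesssim1$. Observables at scale $2M$ use the Wick ordering of that scale.

\begin{proposition}\label{prop:consistency}
There is an absolute $c_0>0$ such that, for every observable $O$, w.o.p. the bound $\cB_M(\theta,T)(\bW)\le2/\theta$ implies
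\[
\sup_{0\le t\le T}\big|O(\Phi_t^{2M}(\bW+\bZ))-O(\Phi^M_t\bW)\big|\le M^{-c_0}.
\]
\end{proposition}

\begin{proof}
Write $\Phi=\Phi^M$ and $\by(s)=\Phi_{-s}\bW(s)$. By \eqref{eq:P} and the invariance of both flows, an event which is overwhelming for $\bnu_M$ holds w.o.p. at $\by(s)$, for each fixed $s$. Let $s_*$ be the first time at which $\cB_M(\theta,T)(\by(s))\ge3/\theta$, or $T$ if there is no earlier such time. Put $K=(4/\theta)^{C_0}$.

\emph{Step 1: tameness before $s_*$.} By Proposition \ref{prop:criterion}, w.o.p. the point $\by(s)$ is $K$-tame on $[0,T+\theta]$ for all $s\le s_*$ in a grid of mesh $M^{-4}$. Within distance $1/K$ of such a point, \eqref{eq:extended} shows that the speed of $\by$ is at most $K\sup\|F\|\le M^3$. So $\by(s)$ is $2K$-tame for all $s\le s_*$. In Step 2, estimates at a fixed time $s$ are made on the event that $\by(s)$ is $2K$-tame, which depends only on $\bW(s)$. They are then integrated in $s$ by Minkowski's inequality.

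\emph{Step 2: almost conserved functions.} Let $g$ be either $\{g_\alpha,g_\beta\}$ with $\alpha,\beta\in\mathcal I(\theta,T)$, or $g_{(I,O)}$ with any interval $I\subset[0,T+\theta]$. We claim that, w.o.p.,
\begin{equation}\label{eq:conserved}
\sup_{s\le s_*}|g(\by(s))-g(\by(0))|\le K^CM^{-c}.
\end{equation}
The function $\{g_{(I,O)},\cE_M\}$ is the increment of $O\circ\Phi_s$ over $I$. So, by \eqref{eq:O} and Jacobi's identity, $dg$, $d^2g$ and $\{g,\cE_M\}$ are $\prec K^C$ at $2K$-tame points. By \eqref{eq:extended},
\[
\frac d{ds}g(\by(s))=-\ip{w_s,F(s)},\qquad w_s=\rho_M\nabla_p(g\circ\Phi_{-s})(\bW(s)),\qquad\|w_s\|_{\cH^{1/2}}\prec K^C .
\]
Let $w_s^<$ be the projection of $w_s$ on $E_L$, where $L$ is to be chosen, and put $w_s^>=w_s-w_s^<$. Then
\[
\ip{w_s,F}=\ip{w_s,\bar F}+\ip{w_s^>,F-\bar F}-\ip{w_s^<,\bar F}+\ip{w_s^<,F}.
\]
The first term equals $-\{g,U\circ\Phi_s\}(\by(s))$. We apply Lemma \ref{lem:bracket} for $\bnu_M$, with the cutoff
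\begin{equation}\label{eq:cutoff}
\chi=\big(1-2K\operatorname{dist}(\cdot,\{K\text{-tame points}\})\big)_+
\end{equation}
and $K$ replaced by $2K$. By Proposition \ref{prop:step}, this term is $\prec K^CM^{-1/24}$. By the same proposition, the second term is $\prec K^CL^{-1/2}$ and the third is $\prec K^CLM^{-1/12}$.

For the fourth term, note that $\ip{w_s,f_k}=\{\ip{u,f_k}\circ\Phi_s,g\}(\by(s))$. Its derivative in $s$ has the form
\[
\{\ip{\partial_tu,f_k}\circ\Phi_s,g\}(\by(s))-\ip{w',F(s)},
\]
where $w'$ is a function of $\bW(s)$ and $\|w'\|_{\cH^{1/2}}\prec K^C$. By Proposition \ref{prop:step}, this derivative is $\prec LK^C$ for $\omega_k<L$. We integrate by parts in $s$ and use Lemma \ref{lem:average}. The fourth term then contributes $\prec K^CL^4M^{-c}$. Taking for $L$ a small absolute power of $M$ proves \eqref{eq:conserved}.

\emph{Step 3: conclusion.} For small $\delta$, the right-hand side of \eqref{eq:conserved} is at most $M^{-c/2}$. Applying this to the brackets shows that $s_*=T$. Applying it to $I=[t,t+\theta']$, with $\theta'=M^{-c/4}$, shows that the averages of $O(\Phi_s\bW(t))$ and $O(\Phi_{s+t}\bW)$ over $s\in[0,\theta']$ differ by at most $M^{-c/4}$.

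It remains to remove the averages and the field $Z$. Let $O$ be quadratic; the linear case is immediate. Let $O_L$ be obtained by projecting $u$ on $E_L$, with the corresponding Wick ordering. Since $\|1_{\Lambda\ge L}\Lambda^{-1}\|_{S_4}\lesssim L^{-1/4}$, Proposition \ref{prop:transfer} gives $O-O_L\prec L^{-1/4}$. In the same way, $O(W+Z)-O(W)\prec M^{-1/4}$. The time derivative of $O_L$ is $\prec L^2$. So $O$ oscillates by $\prec L^{-1/4}+\theta'L^2$ over a time $\theta'$, and we take $L=(\theta')^{-4/9}$.
\end{proof}

\begin{proposition}\label{prop:brackets}
Let $t\le T$, and let $\alpha,\beta$ have intervals in $[0,t]$. W.o.p., if $\cB_M(\theta,T)(\bW)\le1/\theta$ and $\bW+\bZ$ is $\theta^{-2C_0}$-tame on $[0,t]$ for $\Phi^{2M}$, then
\[
\big|\{g^{2M}_\alpha,g^{2M}_\beta\}(\bW+\bZ)-\{g_\alpha^M,g_\beta^M\}(\bW)\big|\le M^{-c_0/3}.
\]
\end{proposition}

\begin{proof}
We regard all functions as functions of $\bX$. The difference equals
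\[
\{g^{2M}_\alpha-g^M_\alpha,g^{2M}_\beta\}+\{g^M_\alpha,g^{2M}_\beta-g^M_\beta\}.
\]
Put $K=\theta^{-2C_0}$. Let $\chi$ be the product of three factors: the cutoff \eqref{eq:cutoff} for $\bW$ on $[0,T]$, the same cutoff for $\bW+\bZ$ on $[0,t]$, and $\min(1,(2-\theta\cB_M(\theta,T))_+)$. By Proposition \ref{prop:criterion}, w.o.p. the assumptions imply $\chi=1$.

On $\{\chi>0\}$, the gradient of $\chi$ and the first two derivatives of the four functions are $\prec K^C$. So are their brackets with $\cE$. For $g^M_\alpha$ this uses $\{g^M_\alpha,\cE\}=\{g^M_\alpha,\cE_M\}-\ip{\rho_M\nabla_pg^M_\alpha,F}$ and Proposition \ref{prop:step}. By Proposition \ref{prop:consistency}, the two differences are $\prec M^{-c_0}$ on $\{\chi>0\}$. Lemma \ref{lem:bracket} gives the bound $K^CM^{-c_0/2}$, which suffices for small $\delta$.
\end{proof}

\subsection{Induction on scales}

We now work under the measure $\PP$ of Section \ref{sec:limit}, and evaluate all quantities at scale $M$ at the point $\bW_M$. We fix $\delta$ so small that the preceding propositions apply and $C_0\delta\le1/20$.

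\begin{proposition}\label{prop:induction}
Let $T\in\theta_{M_0}\mathbb N$ be bounded. Outside an event whose probability is negligible in $M_0$, the condition
\begin{equation}\label{eq:start}
\sup_{0\le t\le T}\|D\Phi^{M_0}_t\|\le M_0^{\delta/4}
\end{equation}
implies the following for all dyadic $M\ge M_0$. For all dyadic $\theta\in[1/M,\theta_{M_0}]$,
\begin{equation}\label{eq:induction}
\cB_M(\theta,T)\le\max(M_0^{2\delta/3},\theta^{-1/2})+\sum_{M_0\le M'<M}(M')^{-c_0/3},
\end{equation}
the sum being over dyadic $M'$. Moreover, the conclusion of Proposition \ref{prop:consistency} holds for all observables of frequency at most $2M$.
\end{proposition}

\begin{proof}
At each scale $M\ge M_0$ we discard the exceptional events of \eqref{eq:O} and of Propositions \ref{prop:criterion}, \ref{prop:consistency} and \ref{prop:brackets}, for the polynomially many times and indices used below. By \eqref{eq:P}, their total probability is negligible in $M_0$.

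For $M=M_0$, \eqref{eq:induction} follows from \eqref{eq:start} and \eqref{eq:O}. Suppose that it holds at scale $M$. Then $\cB_M(\theta_M,T)\le1/\theta_M$, so Proposition \ref{prop:consistency} applies. With $\theta=\theta_{2M}$ we also have $\cB_M(\theta,T)+1\le1/\theta$.

We show by induction on $t\in\theta\mathbb N$, $t\le T$, that $\cB_{2M}(\theta,t)\le1/\theta$. This is trivial for $t=0$. If it holds at $t<T$, then $\bW_{2M}$ is $\theta_M^{-2C_0}$-tame on $[0,t+\theta]$, by Proposition \ref{prop:criterion}. Proposition \ref{prop:brackets} then gives
\[
\cB_{2M}(\theta,t+\theta)\le\cB_M(\theta,T)+1\le1/\theta .
\]

Thus $\bW_{2M}$ is $\theta_M^{-2C_0}$-tame on $[0,T]$. Another application of Proposition \ref{prop:brackets} gives \eqref{eq:induction} at scale $2M$ for all steps $\theta\ge1/M$. For the remaining step $1/(2M)$, tameness and \eqref{eq:O} bound the brackets by $M^\eps\theta_M^{-4C_0}\le(2M)^{1/2}$.
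\end{proof}

\subsection{Removal of the truncation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By time reversal it suffices to consider $t\ge0$.

\emph{Step 1: the linearized flow on long intervals.} Take $T_0=\theta_{M_0}$. By Proposition \ref{prop:criterion}, \eqref{eq:start} holds w.o.p. with $T=T_0$. So, for large $M_0$, \eqref{eq:induction} holds for all $M\ge M_0$ with probability at least $1-T_0^2$. On this event we apply Proposition \ref{prop:criterion} with an arbitrarily small exponent in place of $\delta$. Together with \eqref{eq:P}, this gives
\[
\limsup_{M\to\infty}\bnu_M\Big(\sup_{t\le T_0}\|D\Phi^M_t\|>M^\eps\Big)\le T_0^2\qquad\text{for every }\eps>0 .
\]
Let $T$ be an integer. By invariance and the chain rule over $T/T_0$ intervals, the same statement holds on $[0,T]$ with right-hand side $TT_0$. Letting $M_0\to\infty$, we find that
\[
\lim_{M\to\infty}\bnu_M\Big(\sup_{t\le T}\|D\Phi_t^M\|>M^\eps\Big)=0 .
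\]
In other words, for every integer $T$ the probability of \eqref{eq:start} tends to one as $M_0\to\infty$.

\emph{Step 2: convergence.} Put $\bu_M(t)=\Phi^M_t\bW_M$. By Step 1 and Proposition \ref{prop:induction}, almost surely, for all large $M$ and all $k$,
\[
\sup_{t\le T}|\ip{u_{2M}(t)-u_M(t),f_k}|\le M^{-c_0}.
\]
By invariance, Proposition \ref{prop:transfer} and the Borel--Cantelli lemma, we also have, for large $M$,
\[
\sup_{t\le T}|\ip{\partial_t^2u_M,f_k}|\le M^\eps\omega_k,\qquad\sup_{t\le T}\|\bu_M\|_{\cH^{-1/2}\times\cH^{-3/2}}\le M^\eps .
\]
Interpolation in time bounds the difference of the velocities in the mode $k$ by $\omega_kM^{-c_0/3}$. We use these bounds for $\omega_k$ below a small power of $M$, and the last estimate for the other modes. This gives $\sup_{t\le T}\|\bu_{2M}-\bu_M\|_{\mathcal S}\le M^{-c(\kappa)}$. So $\bu_M$ converges almost surely, at a polynomial rate.

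By Section \ref{sec:limit}, we may take $\bW_M$ to be \eqref{eq:data}. Given $\bu_0$, the trajectories $\bu_M$ are independent, because they depend on disjoint sets of modes of $\mathbf g$. By Kolmogorov's zero--one law, their limit is almost surely a measurable function $\Phi\bu_0$ of $\bu_0$ alone. This proves the first assertion, and $\Phi_0=\mathrm{Id}$.

\emph{Step 3: invariance.} By \eqref{eq:P} and the invariance of $\bnu_M$, the laws of $(\bu_M(s),\bu_M(s+t))$ and $(\bu_M(0),\bu_M(t))$ differ by $o(1)$ in total variation. So $(\Phi_s\bu_0,\Phi_{s+t}\bu_0)$ has the law of $(\bu_0,\Phi_t\bu_0)$. This gives both the invariance and the group property.

Finally, let $\mathbf v_M$ be as in the second assertion. By \eqref{eq:P}, $(\mathbf v_M,\Phi^M\mathbf v_M)$ converges in law to $(\bu_0,\Phi\bu_0)$. Hence so does $(\bu_0,\Phi^M\mathbf v_M)$. Approximating $\Phi$ in $\bnu$-measure by continuous maps, we conclude that $\Phi^M\mathbf v_M\to\Phi\bu_0$ in probability.
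\end{proof}

\appendix
\section{The Anderson resolvent at high energy}\label{app}

Here probabilities refer to $\xi$. Fix a small $\eps>0$ and a large integer $A$, and put $\eta=M^\eps$ and $\ell=M^{-A}$. Let
\[
\mathcal D=\{z:\ 1/2\le\operatorname{Re}z\le2M^2,\ \eta/2\le\operatorname{Im}z\le2\eta\}.
\]

\begin{lemma}\label{lem:resolvent}
Uniformly in $z\in\mathcal D$, the operator $R=(-\Delta+\xi_\ell+c_\ell-z^2)^{-1}$ satisfies
\[
\sup_{r\ge M^{-6}}r^{1/2}\Big|R(x,y)-\frac{e^{izr}}{4\pi r}\Big|\prec1,\qquad\|R\|_{L^{4/3}\to L^4}\prec|z|^{-1/2}.
\]
\end{lemma}

\begin{proof}
Put $w=r^{-1}(1+\eta r)^{-2}$. Splitting a convolution according to which of the two distances is larger, we get
\begin{equation}\label{eq:w}
w^2*w^2\lesssim\min(w^2/\eta,1/r),\qquad w*w\lesssim\min(w/\eta,1).
\end{equation}
The free resolvent $R^0_\zeta=(-\Delta-\zeta^2)^{-1}$ is the periodization of $e^{i\zeta|x|}/(4\pi|x|)$. For $\operatorname{Im}\zeta\ge\eta/4$ it satisfies $|R^0_\zeta|\le A_0w$, with $A_0$ absolute, and $|\partial_\zeta R^0_\zeta|\lesssim1$.

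For $\sigma\in[0,1]$ let
\[
R=(-\Delta+\sigma\xi_\ell+\sigma^2c_\ell-z^2)^{-1},\qquad\bar R=\E R,\qquad\zeta^2=z^2+\sigma^2\Big(\int\varrho_\ell\bar R-c_\ell\Big),
\]
where $\zeta$ is the root closer to $z$. The operator $\bar R$ is convolution with an even kernel, and $\|R\|\le|\operatorname{Im}z^2|^{-1}\lesssim|z|^{-1}$. Two applications of the resolvent identity show that $R-R^0_z$ has a bounded kernel. This kernel is H\"older continuous in $(x,y,z,\sigma)$, with constants polynomial in $M^A$ and $\|\xi_\ell\|_{L^\infty}$. We use a continuity argument in $\sigma$, with the hypothesis
\begin{equation}\label{eq:boot}
\PP(|R|\le4A_0w\text{ everywhere})\ge1/2,\qquad|\zeta^2-z^2|\le\eta|z|/8 .
\end{equation}
It holds for $\sigma=0$, and it implies $\operatorname{Im}\zeta\ge\eta/4$.

\emph{Fluctuations.} Suppose that $|R|\le4A_0w$, and add to $\xi$ a function $h$ with $\|h\|\le\eta^{1/4}$. By the Cauchy--Schwarz inequality and \eqref{eq:w}, each term of the Neumann series gains a factor $O(\eta^{-1/4})$. So the new resolvent is bounded by $8A_0w$. By \eqref{eq:boot} and the Gaussian isoperimetric inequality, $|R|\le8A_0w$ w.o.p. Hence all moments of $\sup|R|/w$ are bounded.

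The Malliavin derivative of $R(x,y)$ is $-\sigma a_\ell*(R(x,\cdot)R(\cdot,y))$. So (G3) and \eqref{eq:w} give, uniformly in $x,y$,
\begin{equation}\label{eq:fluct}
|R-\bar R|\prec\min(\eta^{-1/2}w,\,r^{-1/2}).
\end{equation}

\emph{The mean.} We integrate by parts in $\E[\xi_\ell(x)R(x,y)]$ and take the expectation of the equation for $R$. This gives
\begin{equation}\label{eq:sc}
\bar R=R^0_\zeta+\sigma^2R^0_\zeta*\Upsilon+\sigma^2\,\mathsf D*\bar R,
\end{equation}
where
\begin{align*}
\Upsilon(x-y)&=\int\varrho_\ell(x-x')\operatorname{Cov}(R(x,x'),R(x',y))\,dx',\\
\mathsf D(x)&=\int\varrho_\ell(h)\bar R(h)\big(R^0_\zeta(x-h)-R^0_\zeta(x)\big)\,dh .
\end{align*}
The covariance is taken without complex conjugation. We use the Gaussian inequality $|\operatorname{Cov}(F,F')|\le\int\|D_vF\|_{L^2}\|D_vF'\|_{L^2}dv$. It bounds $|\Upsilon(x-y)|$ by a constant times
\[
\iiint\varrho_\ell(x-x')\varrho_\ell(v-v')\,w(x-v)w(v-x')w(x'-v')\,w(v'-y)\,dx'dv\,dv' .
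\]
The integral over $x',v$ is bounded by the value of $w^3$ at distance $|x-v'|+\ell$. Therefore $|\Upsilon|\lesssim w\log M$.

The function $\varrho_\ell\bar R$ is even, is supported in $|h|\lesssim\ell$, and has mass $\lesssim1/\ell$. Taylor's formula for $r\gg\ell$, and a direct estimate for $r\lesssim\ell$, give $|\mathsf D|\lesssim\ell r^{-1}((r+\ell)^{-2}+|z|^2)$. So \eqref{eq:sc} yields
\begin{equation}\label{eq:meanR}
|\bar R-R^0_\zeta|\lesssim\big(\min(1,w/\eta)+\ell/r\big)\log M+\ell|z|^2 .
\end{equation}

The right-hand sides of \eqref{eq:fluct} and \eqref{eq:meanR} are smaller than $w$ by a power of $M$. Hence $|R|\le2A_0w$ w.o.p. We also have $|R^0_\zeta-(4\pi r)^{-1}|\lesssim|z|$. Integrating \eqref{eq:meanR} against $\varrho_\ell$ and using the value of $c_\ell$, we get $|\zeta^2-z^2|\lesssim|z|+\log M\lesssim|z|$. Both parts of \eqref{eq:boot} are thus strictly improved, so they hold up to $\sigma=1$. Since $|\zeta-z|\lesssim1$, the first assertion follows from \eqref{eq:fluct} and \eqref{eq:meanR}.

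\emph{The $L^{4/3}\to L^4$ bound.} Sogge's cluster estimates \cite{So} for the Laplacian, with Sobolev's inequality at frequencies above $2|z|$, give $\|R^0_\zeta\|_{L^{4/3}\to L^4}\prec|z|^{-1/2}$. By \eqref{eq:sc} and Young's inequality, $\bar R$ satisfies the same bound.

Let $B,B'$ be cubes of side $s\ge1/|z|$. By (G3) and (G2), the moments of $\|1_B(R-\bar R)1_{B'}\|$ are bounded by those of $\|1_BR\xi'R1_{B'}\|$, with $\xi'$ an independent white noise. Conditionally on $R$, both flattenings of this Gaussian operator are at most
\[
\|R\|\,\sup_v\|R(v,\cdot)\|_{L^2(B\cup B')}\prec s^{1/2}/|z| .
\]
So (G4) gives $\|1_B(R-\bar R)1_{B'}\|\prec s^{1/2}/|z|$.

Take a Whitney decomposition of the complement of the diagonal into products $B\times B'$. The part of $R-\bar R$ at scale $s$ has norm $\prec s^{1/2}/|z|$ on $L^2$. By \eqref{eq:fluct}, it has norm $\prec s^{-1/2}$ from $L^1$ to $L^\infty$. Interpolation gives $|z|^{-1/2}$ for each of the $O(\log M)$ scales. The part $r\lesssim1/|z|$ is handled by \eqref{eq:fluct} and Young's inequality.
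\end{proof}

By a union bound on a grid and the Borel--Cantelli lemma, these bounds hold almost surely with constant $M^\eps$, for all large dyadic $M$ and all $z\in\mathcal D$. Now let $z=\omega+i\eta$ with $1\le\omega\le M^2$. Then $\mathbf R(z)=(\HH-z^2)^{-1}$ equals $(H-z'^2)^{-1}$ for some $z'\in\mathcal D$ with $|z'-z|=o(1)$. By Theorem \ref{thm:known},
\begin{equation}\label{eq:rate}
\|\mathbf R(z)-R(z')\|\lesssim M^{C-cA}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Take $M\approx n$ and $z=n+i\eta$. As quadratic forms, $\pi_n\lesssim n\eta\operatorname{Im}\mathbf R(z)$. Let $\|g\|_{L^{4/3}}=1$. Functions in the range of $\pi_n$ are H\"older continuous with polynomial bounds. So mollifying $g$ at scale $M^{-A'}$ changes $\pi_ng$ by $O(1)$, if $A'$ is large. For $A\gg A'$, \eqref{eq:rate} and Lemma \ref{lem:resolvent} give $\|\pi_ng\|^2\lesssim M^{2\eps}n^{1/2}$. The first bound follows by duality.

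Let $\chi$ be a Schwartz function with $\chi\ge1$ on $[0,1]$ and compactly supported Fourier transform. For each $x$, the functions $\chi(t)e^{it\Lambda}\pi_nf(x)$ are almost orthogonal in $H^{1/4}(\R)\subset L^4(\R)$. By Minkowski's inequality,
\[
\|\chi e^{it\Lambda}f\|_{L^4}^2\lesssim\sum_nn^{1/2}\|\chi e^{it\Lambda}\pi_nf\|^2_{L^2_tL^4_x}\lesssim\sum_nn^{1+2\eps}\|\pi_nf\|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hadamard}]
We have $\mathbf R(z)=\HH^{-1}+z^2\HH^{-2}+z^4\HH^{-1}\mathbf R(z)\HH^{-1}$. So its kernel is $O(|z|^C/r)$ on the line $\operatorname{Im}z=\eta$, and it is H\"older continuous off the diagonal with constants polynomial in $|z|$ and $1/r$. We average over balls of radius $M^{-A'}$, with $1\ll A'\ll A$. Lemma \ref{lem:resolvent}, \eqref{eq:rate} and complex conjugation give
\begin{equation}\label{eq:final}
\Big|\mathbf R(z)(x,y)-\frac{e^{izr}}{4\pi r}\Big|\lesssim M^\eps r^{-1/2}\qquad\text{for }1\le|\omega|\le M^2,\ r\ge M^{-5}.
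\end{equation}

Take $\eps<\delta$; losses $M^{C\eps}$ are allowed. After a cutoff in time, both kernels in the proposition have densities $\lesssim K^3\ip{\omega/K}^{-2}$. So we may assume that $K\ge\eta^2$ and $r\ge M^{-5}$.

Let $\tilde\varphi$ be obtained by smoothly restricting the Fourier transform of $\varphi(\cdot/K)$ to $[-1/\eta,1/\eta]$. This function is entire, and it differs from $\varphi(\cdot/K)$ by a negligible Schwartz function. In the strip $|\operatorname{Im}z|\le\eta$ it is $O(\ip{z/K}^{-n})$ for all $n$. By Taylor's formula in the imaginary direction, it is negligible there when $|\operatorname{Re}z|\le1$.

Put $f_t(z)=e^{itz}\tilde\varphi(z)+e^{-itz}\tilde\varphi(-z)$. Up to a negligible smooth error, $e^{it\Lambda}\varphi(\Lambda/K)$ equals
\[
f_t(\Lambda)=\frac1{\pi i}\int_{\operatorname{Im}z=\eta}f_t(z)\,z\,\mathbf R(z)\,dz,
\]
by Cauchy's formula. The same formula holds for $|\nabla|$ on $\R^3$, with $e^{izr}/(4\pi r)$ in place of $\mathbf R(z)$. We subtract the two formulas and use \eqref{eq:final}; the rest of the contour is negligible. The difference is a sum of two terms $e^{\mp\eta t}\int e^{\pm it\omega}\mathsf e_\pm\,d\omega$, with $|\mathsf e_\pm|\lesssim M^\eps Kr^{-1/2}\ip{\omega/K}^{-2}$. For $|t|\le M^{-\delta}$, the factors $e^{\mp\eta t}$ agree with bump functions at scale $1/\eta$. Since $\eta\le K$, convolution with their Fourier transforms preserves the bound.
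\end{proof}

\end{document}
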